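\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fK}{\mathfrak K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\title{Wigner--Dyson statistics for quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Bohigas--Giannoni--Schmit conjecture for two classes of quantum graphs with rationally independent edge lengths. In the first, the vertex amplitudes are small compared with the spectral gap of the classical dynamics. The second consists of expanders of fixed degree and logarithmic girth with equi-transmitting vertices. As the graph grows, the unfolded spectrum converges to the sine process of the G.O.E or of the G.U.E. The graphs, lengths and vertex conditions are deterministic and can be chosen explicitly.
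\end{abstract}

\section{Introduction}
Bohigas, Giannoni and Schmit \cite{BGS} conjectured in 1984 that the energy levels of a classically chaotic quantum system have the local statistics of large random matrices. In 1997, Kottos and Smilansky \cite{KS} observed these statistics numerically for Laplacians on well connected metric graphs, which have since been a standard setting for the conjecture. We begin with the relevant definitions; see \cite{BK,Mehta} for background.

\begin{itemize}
\item A quantum graph consists of a simple graph with a set $E$ of $N$ edges, lengths $L_e>0$, and for each vertex $v$ a unitary matrix $\sigma_v$ indexed by the half-edges at $v$. We identify a half-edge $j$ with the directed edge (bond) arriving through it, and write $\bar j$ for the other half. Set $\sigma=\oplus_v\sigma_v$, let $J$ exchange $j$ and $\bar j$, and let $L$ be the diagonal $2N\times2N$ matrix of lengths.
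\item The spectrum is the set $\{k_a\}$ of real $k$ for which $1-e^{ikL}J\sigma$ has a kernel, counted with the dimension of that kernel. Its density is $\rho=\Tr L/2\pi$. If the $\sigma_v$ are Hermitian, the $k_a^2$ with $k_a>0$ are the positive eigenvalues of a self-adjoint Laplacian on the metric graph.
\item The classical dynamics moves from $j$ to $\bar i$ with probability $|\sigma_{ij}|^2$. We set $\beta=1$ if $\sigma=\sigma^T$ and $\beta=2$ otherwise. The gap $\gamma$ is the largest number such that
\[
\tfrac12\sum_{i,j}|\sigma_{ij}|^2|y_j-y_{\bar i}|^2\ge\gamma\sum_j|y_j|^2\quad\text{whenever }\sum_jy_j=0
\]
and, if $\beta=2$, such that also $\frac12\sum_{i,j}|\sigma_{ij}y_j-\sigma_{ji}y_{\bar i}|^2\ge\gamma\sum_j|y_j|^2$ for all $y$. The second inequality measures the breaking of time reversal symmetry.
\item A vertex of degree $q+1$ is equi-transmitting \cite{HSW} if $\sigma_v$ has zero diagonal and all its other entries have modulus $q^{-1/2}$.
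\item The circular ensemble of size $n$ is the law of $uu^T$ ($\beta=1$) or of $u$ ($\beta=2$), where $u$ is Haar distributed on $U(n)$. Its eigenangles, multiplied by $n/2\pi$, converge in law to a stationary process $\Sine_\beta$ of intensity one. The number of them in a fixed interval has bounded variance. Point configurations carry the vague topology.
\end{itemize}

A fixed graph does not have exactly $\Sine_\beta$ statistics, so the conjecture concerns sequences of graphs. Barra and Gaspard \cite{BG} showed that for rationally independent lengths the average over $k$ is an average over independent phases. Tanner \cite{Tanner} conjectured random matrix statistics when the classical gap is much larger than $1/N$. Kirchhoff star graphs show that some such condition is needed \cite{BKe}. The conjecture is supported by periodic orbit expansions \cite{BSW} and by the supersymmetric computations of Gnutzmann and Altland \cite{GA} and of Pluha\v r and Weidenm\"uller \cite{PW}, which are not rigorous. Quantum ergodicity has been proved for equi-transmitting expanders \cite{BW}. To our knowledge, convergence to $\Sine_\beta$ had not been proved for any explicit sequence of quantum graphs.

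Bulk universality is now known for band matrices \cite{YY}, for random regular graphs \cite{BH,OAI} and for polynomials in Wigner matrices \cite{GHW}. In these models the matrix entries or the graph itself are random. In ours, the only averaging is over $k$.

We work with the following more general model. The integer $b\ge1$ and the number $L_*$ do not depend on $N$.

\medskip\noindent$\bullet$ $E$ is a set of $N$ edges, $\cH_B=\oplus_{e\in B}\C^b$ for $B\subset E$, and $V$ is a deterministic unitary on $\cH_E$ with $b\times b$ blocks $V_{ef}$. The matrices $L$, $t$ and $D=t^2$ act on the block $e$ as scalars $L_e\in[1,L_*]$, $t_e$ and $d_e$. The $t_e$ are independent and uniform on the unit circle. With $\rho=\Tr L/2\pi$, we set
\[
\xi_N=\{\rho k:\ \ker(1-e^{ikL}DV)\neq0\}\quad\text{(with multiplicities)}.
\]

\noindent$\bullet$ For block diagonal matrices $x,h$, let $\|h\|_2$ be the Hilbert--Schmidt norm, $\|h\|_1=\sum_e\|h_e\|_2$, and
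\[
\cE_{V,W}(x)=\tfrac12\|Vx-xW\|_2^2,\qquad \Gamma_{V,W}(h)=\sup_x\{2\Re\Tr h^*x-\cE_{V,W}(x)\}.
\]
Hypothesis (H) is that, with $\eps=(\log N)^{-50}$,
\begin{enumerate}
\item $\|V_{ef}\|_2^2\le\eps$ for all $e,f$;
\item $\Gamma_{V,V}(h)\le(1+\eps)\|h\|_2^2+\eps\|h\|_1^2$ whenever $\Tr h=0$;
\item either $V=V^T$ (then $\beta=1$), or $\Gamma_{V,V^T}(h)$ obeys the same bound for all $h$ (then $\beta=2$).
\end{enumerate}
For $b=1$, $\Gamma_{V,V}$ is the Green function of the symmetrization of the Markov chain $|V_{ef}|^2$. Thus the second condition is a form of transience.

Our two theorems are the following.

\begin{theorem}\label{graphs}
Consider a sequence of quantum graphs with $N\to\infty$ edges, a common value of $\beta$, and rationally independent lengths in $[1,L_*]$. Assume one of the following.
\begin{itemize}
\item[(a)] $\max_{i,j}|\sigma_{ij}|^2\le\gamma(\log N)^{-52}$.
\item[(b)] All vertices are equi-transmitting of a fixed degree $q+1\ge3$, the girth is at least $c\log N$ for some $c>0$, and $\gamma\ge N^{-o(1)}$.
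\end{itemize}
Then, for every bounded continuous function $f$ of a configuration,
\[
\lim_{N\to\infty}\lim_{K\to\infty}\frac1K\int_0^Kf\big(\{\rho(k_a-k)\}_a\big)\,dk=\E f(\Sine_\beta).
\]
\end{theorem}

\begin{theorem}\label{general}
Under (H), $\xi_N$ converges in law to $\Sine_\beta$.
\end{theorem}

\begin{remark}\label{example}
Take the $6$-regular Ramanujan graphs of \cite{LPS}. Let each $\sigma_v$ be a symmetric conference matrix of order $6$ divided by $\sqrt5$, and let the lengths be $\sqrt p/\lfloor\sqrt p\rfloor$ for distinct primes $p$. These explicit Laplacians satisfy (b) with $\beta=1$. Complete graphs with symmetric equi-transmitting vertices satisfy (a).
\end{remark}

\begin{remark}
When $b=1$ and $|V_{ef}|^2=O(1/N)$, Lemma \ref{criterion} shows that (H) holds as soon as the forms $\cE$ that enter it have gap at least $(\log N)^{52}/N$. This is Tanner's threshold up to a logarithmic factor. Kirchhoff vertex conditions have strong backscattering and are not covered by our theorems.
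\end{remark}

Both theorems rest on a statement about open graphs. For $B\subset E$ and $C=E\setminus B$, the matrix
\begin{equation}\label{SB}
S_B=V_{BB}+V_{BC}(D_C^{-1}-V_{CC})^{-1}V_{CB}
\end{equation}
is almost surely defined and unitary. It is the scattering matrix obtained by cutting the edges of $B$ open. Set $U_B=t_BS_Bt_B$ and $U=U_E=tVt$.

\begin{lemma}\label{key}
Assume (H) and fix $n\ge2$. Let $A$ consist of $n$ independent edges, drawn with probabilities $p_e=L_e/\sum_fL_f$ and independently of $t$. Then $U_A$ converges in law to the circular ensemble of size $bn$.
\end{lemma}
We ignore the event, of probability $O(1/N)$, that an edge is drawn twice. Lemma \ref{key} is an instance of the prediction of Bl\"umel and Smilansky \cite{BS} for chaotic scattering.

The open graphs resemble a construction of Belinschi and Capitaine \cite{BC}. They compare a linear pencil in Wigner and deterministic matrices with a model, still depending on the dimension, in which only the random part is replaced by free variables. Operator-valued subordination then reduces the resolvent of that model to a resolvent of the part that was kept. For the pencil $1-DV$, making the phases in $B$ free produces exactly the open graph \eqref{SB}. A single comparison does not reach the scale of one level. We therefore go through the whole chain of partially free models, from $B=E$ to $|B|=O(1)$, restoring one phase at a time in random order.

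Several ingredients are borrowed. The composition rule for scattering matrices is in \cite{KoS}, and the use of analyticity to average them goes back to \cite{MPS}. The link between corners of Cayley transforms, circular ensembles and the sine process appears in \cite{Ne,BO}. The control of a Dirichlet form along a random elimination by a matrix martingale is adapted from Kyng and Sachdeva \cite{KyS}.

Section \ref{reduction} reduces the theorems to the conclusion of Lemma \ref{key}. Sections \ref{notations} and \ref{subordination} contain notations and algebraic identities. Lemma \ref{key} is proved in Section \ref{main}, which is the core of the paper, and Theorem \ref{graphs} in Section \ref{proofgraphs}. The Appendix states two standard inequalities and proves a bound on sums over paths.

\section{Reduction to scattering matrices}\label{reduction}
The eigenangles of $e^{ikL}U$ increase with $k$ at speeds in $[1,L_*]$, so $\xi_N$ is a continuous function of $D$. By the Kronecker--Weyl theorem, the inner limit in Theorem \ref{graphs} equals $\E f(\xi_N)$ with $V=J\sigma$. The next proposition does not use (H). Together with Lemma \ref{key}, it gives Theorem \ref{general}.

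\begin{proposition}\label{sampling}
If the conclusion of Lemma \ref{key} holds for every $n\geq2$, then $\xi_N$ converges in law to $\Sine_\beta$.
\end{proposition}
\begin{proof}
For $x>0$, let $\mathsf n(x)$ count the points of $\xi_N$ in $(0,x]$. Let $\mathsf n_A(x)$ count the eigenvalues $e^{-i\vartheta}$ of $U_A$ with $0<\vartheta\le2\pi x/bn$. The law of each $U_B$ is rotation invariant, so its eigenangles have uniform intensity and $\E\mathsf n_A(x)=x$. If $\Theta$ denotes the sum of the eigenangles taken in $[0,2\pi)$, and $k=x/\rho$, then
\[
2\pi\mathsf n(x)=k\Tr L+\Theta(U)-\Theta(e^{ikL}U).
\]
The last two variables have the same law, so $\E\mathsf n(x)=x$ too.

We claim that every subsequence in $N$ has a further subsequence along which, for $0<x'<x$,
\begin{equation}\label{onesided}
\lim_{n\to\infty}\limsup_{N\to\infty}\PP\big(\mathsf n_A(x')>\mathsf n(x)\big)=0 .
\end{equation}
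Let $H=i(1+U)(1-U)^{-1}$, a Hermitian matrix. By Schur's formula,
\[
H_{AA}=i(1+U_A)(1-U_A)^{-1}.
\]
Hence $\mathsf n_A(x')$ counts the eigenvalues of $H_{AA}/n$ above $n^{-1}\cot(\pi x'/bn)$, a threshold which tends to $b/\pi x'$. For small $k>0$, the map $\psi\mapsto(1-U)\psi$ identifies $\ker(1-e^{ikL}U)$ with $\ker(H-\cot(kL/2))$. Since $\cot y$ decreases and is at most $1/y$, $\mathsf n(x)$ is at least the number of eigenvalues of $\hat H=p^{1/2}Hp^{1/2}$ above $b/\pi x$.

Fix $\eta>0$. By uniform intensity, $\|H\|/N$ is tight. For the same reason, the eigenvalues of $H/N$ of modulus above $s$ number $O(1/s)$ on average, and the squares of the others have expected sum $O(s)$. Recall that $p_e\le L_*/N$. So there is an $r$, independent of $N$, with the following property. Write $H=H'+H''$, where $p^{1/2}H'p^{1/2}$ is the part of $\hat H$ carried by its $r$ eigenvalues of largest modulus, which is its best approximation of rank $r$. Then
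\[
\sum_{e,f}p_ep_f\|H''_{ef}\|_2^2\le\eta^4\quad\text{with probability at least }1-\eta.
\]
By Markov's inequality, the part of $H''_{AA}/n$ outside the diagonal blocks has norm at most $\eta$ with probability at least $1-2\eta$.

Write $H'_{ef}=v(e)\mu v(f)^*$, where $\mu$ is the diagonal matrix of those $r$ eigenvalues and $\sum_ep_ev(e)^*v(e)=I_r$. The random measures $\sum_ep_e\delta_{v(e)}$ are tight. Pass to a subsequence along which they converge in law for every $r$. By Fatou's lemma, the limit satisfies $\int v^*v\le I_r$. The law of large numbers, applied conditionally on the limit, gives
\[
\frac1n\sum_{e\in A}v(e)^*v(e)\le1+\eta,\qquad \frac{\|\mu\|}n\max_{e\in A}\|v(e)\|^2\le\eta,
\]
with probability tending to one as $N\to\infty$ and then $n\to\infty$. On this event and for $y>0$, $H'_{AA}/n$ has no more eigenvalues above $(1+\eta)y$ than $\hat H$ has above $y$.

It remains to bound $\max_{e\in A}\|H_{ee}\|/n$, and by assumption we may do so for the circular ensemble. Its Cayley transform $\tilde H$ is invariant under orthogonal or unitary conjugation. So, given its spectrum, each entry has second moment at most $Cn^{-2}((\Tr\tilde H)^2+\|\tilde H\|_2^2)$. By uniform intensity, this quantity is $O(\log^2n)$ in probability. A union bound over $O(n)$ entries shows that the maximum tends to $0$ in probability.

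Thus $\|H''_{AA}\|/n\le3\eta$ with probability at least $1-2\eta-o(1)$. Weyl's inequality gives \eqref{onesided}, since $\eta$ is arbitrary.

Finally,
\[
\E|\mathsf n(x)-\mathsf n_A(x')|=x-x'+2\E(\mathsf n_A(x')-\mathsf n(x))_+ .
\]
The last term vanishes in the double limit, by \eqref{onesided} and the variance bound for circular ensembles. Letting $x'\to x$, we see that $\E|\mathsf n(x)-\mathsf n_A(x)|$ vanishes in that limit. The same holds on the negative axis, with $-H$ in place of $H$. Therefore the joint laws of the counts of $\xi_N$ converge to those of $\Sine_\beta$.
\end{proof}

\section{Notations}\label{notations}
\begin{itemize}
\item We close the edges in a uniformly random order, independent of $t$. At \emph{level} $j$ the set $B_j$ of open edges has $j$ elements, so $j$ decreases with time. We write $S_j=S_{B_j}$. The $\sigma$-field $\cF_j$ records the edges closed so far, in order, and their $t_e$.
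\item $\fB$ is the algebra of block diagonal matrices on the current space, and $P_\fB$ is the orthogonal projection onto it. For unitaries $V,W$ we have $\cE_{V,W}(x)=\Re\langle x,(1-\cT)x\rangle$, where $\cT x=P_\fB(V^*xW)$. Hermitian forms are identified with operators.
\item If $\beta=1$, we set $\mathbf S_j=S_j$ and $\fK=\C I$. If $\beta=2$, we set $\mathbf S_j=S_j\oplus S_j^T$, with blocks of size $2b$, and $\fK=\C I\oplus\C I$. We write $\cE_j,\Gamma_j$ for the forms of the pair $(\mathbf S_j,\mathbf S_j)$. The form $\cE_j$ vanishes on $\fK$. For $\beta=2$ it is a direct sum of four forms which, up to transposition or adjunction of the argument, are two copies each of $\cE_{S_j,S_j}$ and $\cE_{S_j,S_j^T}$. So (H) gives
\begin{equation}\label{start}
\Gamma_N(h)\le(1+\eps)\|h\|_2^2+\eps\|h\|_1^2\qquad(h\perp\fK).
\end{equation}
\item Level $j$ is \emph{good} if $\|(S_j)_{ef}\|_2^2\le j^{-0.85}$ for all $e,f$, and $\cE_j(x)\ge\frac12\|x\|_2^2$ for all $x\perp\fK$.
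\end{itemize}
Constants $C,c>0$ may depend on the fixed parameters of the model and on the order of the moments considered.

\section{Partially free models and subordination}\label{subordination}
Let $(u_e)$ be free Haar unitaries in a $C^*$-probability space with trace $\tau$. Fix $B\subset E$. Form $D^B$ and $D^\circ$ from $D$ by replacing $d_e$, for $e\in B$, with $u_e$ and with $0$ respectively. A nonempty word in the $u_e$ without inverses has trace zero. Hence, for $|z|<1$,
\[
(\mathrm{id}\otimes\tau)(1-zD^BV)^{-1}=(1-zD^\circ V)^{-1}.
\]
So the subordination map sends the free phases to $0$. The right-hand side is also the average of $(1-zDV)^{-1}$ over the phases in $B$, which is why martingales appear below. At $z=1$ it exists almost surely. We call it $G^\circ$, and $S_B=(VG^\circ)_{BB}$.

To pass from one such model to the next, let $W$ be unitary on $\cH_C\oplus\cH_B$. Closing $C$ with the phases $D_C$ means forming
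\[
\Xi=(D_C^{-1}-W_{CC})^{-1},\qquad X_W=\begin{pmatrix}\Xi W_{CB}\\ I\end{pmatrix},\qquad W'=W_{BB}+W_{BC}\Xi W_{CB}.
\]
We always close $W^T$ with $D_C$, and $W^*,\bar W$ with $\bar D_C$. The results are $W'^T$, $W'^*$ and $\overline{W'}$. The map $X_W$ extends a vector on $B$ to the solution of $\psi_C=D_C(W\psi)_C$. In particular, one may close edges in several steps, and the maps $X$ compose.

\begin{lemma}\label{identities}
Let $\hat\Xi=\Xi\oplus0$, and let $x=x_C\oplus x_B$ be block diagonal. Then $W'$ is unitary and
\begin{align}
W'^*x_BW'-x_B&=X_W^*(W^*xW-x)X_W,\label{id1}\\
WX_W&=X_{W^*}W',\label{id2}\\
X_WX_W^*&=1+\hat\Xi W+W^*\hat\Xi^*.\label{id3}
\end{align}
\end{lemma}
\begin{proof}
The two components of $WX_W$ are $D_C^{-1}\Xi W_{CB}$ and $W'$, and $D_C$ commutes with $x_C$. This gives \eqref{id1}, and $x=1$ gives unitarity. If $\psi_C=D_C(W\psi)_C$, then $\phi=W\psi$ satisfies $\phi_C=\bar D_C(W^*\phi)_C$, which is \eqref{id2}. For \eqref{id3}, use $W_{CB}W_{CB}^*=1-W_{CC}W_{CC}^*$ and $\Xi D_C^{-1}=1+\Xi W_{CC}$.
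\end{proof}

When $C=\{e\}$ and $\|W_{ee}\|\le1/2$, we have $\Xi=\sum_{s\ge0}d_e^{s+1}W_{ee}^s$. So $\|\Xi\|\le2$, and every nonempty product of entries of $\Xi$ has mean zero in $d_e$.

\begin{lemma}\label{corner}
Let $F=(1+U)(1-U)^{-1}$, and let $A,B$ be disjoint. Let $\Psi=t^{-1}X_V$, where all of $E\setminus B$ is closed, and let $\Psi_A$ consist of its rows in $A$. Then
\[
F_{AA}=(1+Y)(1-Y)^{-1}+\Psi_AK\Psi_A^*,
\]
where $Y=t_A(S_{A\cup B})_{AA}t_A$ and $K=t_B(F_{BB}-1)t_B^{-1}$.
\end{lemma}
\begin{proof}
Let $G=(1-DV)^{-1}$. The columns of $G^\circ$ in $B$ form $X_V$. By the resolvent identity, the range of $G-G^\circ$ lies in that of $X_V$. So does the range of its adjoint, because $G+G^*=1$ and $G^\circ+G^{\circ*}=1+X_VX_V^*$. Hence $G-G^\circ=X_V(G_{BB}-1)X_V^*$. By Schur's formula, $G^\circ_{AA}=(1-D_A(S_{A\cup B})_{AA})^{-1}$. Now use $F=t^{-1}(2G-1)t$.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{main}
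\subsection{Estimates on the scattering matrices}
\begin{proposition}\label{flat}
Assume (H). There are $m_0$ and $C$ such that, for fixed $M\ge m\ge m_0$ and all large $N$, all levels in $[m,M]$ are good with probability at least $1-C/m$.
\end{proposition}
\begin{proof}
Let $\ell_*=\lceil\log_2N\rceil$ and $\iota_\ell=(1+1/\ell)(\ell_*^{-40}+2^{-0.9\ell})$. For $2\le\ell\le\ell_*$,
\begin{equation}\label{iota}
\iota_{\ell-1}\le C\iota_\ell\le C\ell^{-40},\qquad \iota_{\ell-1}-\iota_\ell\ge\frac{\iota_\ell}{2\ell^2},\qquad \eps+2^{-\ell}\le C\ell^{-7}\iota_\ell .
\end{equation}
At level $j$ write $W=\mathbf S_j$, and let $a_{ef}$ be $\|W_{ef}\|_2^2$ divided by the block size. The matrix $a$ is doubly stochastic. Say that $P(\ell)$ holds at level $j$ if
\begin{itemize}
\item[(i)] $\sum_fa_{kf}^2\le\iota_\ell$ and $\sum_fa_{fk}^2\le\iota_\ell$ for all $k$;
\item[(ii)] $\Gamma_j(h)\le(1+\ell^{-7})(\|h\|_2^2+\eps\|h\|_1^2)$ for all $h\perp\fK$.
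\end{itemize}
By (H) and \eqref{start}, $P(\ell_*)$ holds at level $N$.

Stage $\ell$ runs from level $j_0=\min(N,2^\ell)$ to level $2^{\ell-1}$. Suppose that $\ell$ exceeds a large constant and that $P(\ell)$ holds at level $j_0$. We show that $P(\ell-1)$ holds throughout the stage, except with probability $C2^{-2\ell}$. We stop all processes at the first level where it fails. Before that level, $a_{ef}\le C\ell^{-20}$.

\medskip\noindent{\bf Step 1: one step of the Dirichlet form.}
Close $e$, and let $\cT,\cT'$ be the operators of the pairs $(W,W)$ and $(W',W')$. Given $x$ on $B=B_j\setminus\{e\}$, extend it by
\[
x_e=\sum_{s\ge0}W_{ee}^{*s}W_{Be}^*xW_{Be}W_{ee}^s .
\]
The extension satisfies $(\cT x)_e=x_e$ and $(\cT x)_B=\E_{d_e}\cT'x_B$. So its energy is $\E_{d_e}\cE_{j-1}(x_B)$, and
\begin{equation}\label{mean}
\E_{d_e}\cE_{j-1}(x_B)\ge\min_{x_e}\cE_j(x).
\end{equation}

Let $\Delta=\cE_{j-1}-\E_{d_e}\cE_{j-1}$. Now take any $x$ on $B_j$ and put $y=W^*xW-x$. By \eqref{id1}, the block $f$ of $(\cT'-\E_{d_e}\cT')x_B$ has norm at most
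\[
Ca_{ef}^{1/2}\big(\|y_{ef}\|_2+\|y_{fe}\|_2+a_{ef}^{1/2}\|y_{ee}\|_2\big).
\]
The adjoint of $\cT'$ obeys the same bound with $W^*$ in place of $W$. Let $\cE^e(x)$ be the sum of $\sum_f(\|y_{ef}\|_2^2+\|y_{fe}\|_2^2)$ over these two choices of $y$. Then $\sum_e\cE^e=8\cE_j$. Since $\Delta x\perp\fK$, (ii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{noise}
\Gamma_j(\Delta x)\le 2(\|\Delta x\|_2^2+\eps\|\Delta x\|_1^2)\le C\ell^{-20}\cE^e(x).
\end{equation}

\noindent{\bf Step 2: propagation of (ii).}
We view all forms on the complement of $\fK$ in the algebra $\fB$ of level $j_0$. With $e_i$ the edge closed at level $i$, set
\[
\cL_j(x)=\cE_j(x)+\sum_{j<i\le j_0}\Big(\cE_i(x)-\min_{x_{e_i}}\cE_i(x)\Big).
\]
Then $\cL_{j_0}=\cE_{j_0}$ and $\cL_j\ge\cE_j$, and \eqref{mean} gives $\cL_{j-1}\ge\cL_j+\Delta$. Put $Z=\cL_j^{-1/2}\Delta\cL_j^{-1/2}$. Since $e$ is uniform, \eqref{noise} yields
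\[
\|Z\|\le C\ell^{-10},\qquad \E[Z|\cF_j]=0,\qquad\E[Z^2|\cF_j]\le C\ell^{-20}/j .
\]
In particular the $\cL_j$ stay positive definite.

Let $\kappa=\lfloor c\ell^{10}\rfloor$ with $c$ small, and let $Q_j=\cL_j^{-1/2}\cE_{j_0}\cL_j^{-1/2}$. By monotonicity of eigenvalues and \eqref{LT},
\[
\Tr Q_{j-1}^\kappa\le\Tr\big[Q_j^\kappa(1+Z)^{-\kappa}\big]\le\Tr\big[Q_j^\kappa(1-\kappa Z+C\kappa^2Z^2)\big].
\]
So the conditional mean of $\Tr Q_j^\kappa$ grows by a factor at most $1+C/j$ per step. Its initial value is at most $C2^\ell$. By the maximal inequality, except with probability $C2^{-2\ell}$, we have $\|Q_j\|\le2^{3\ell/\kappa}\le1+C\ell^{-9}$ throughout the stage.

Every $x$ on $B_j$ has an extension with $\cL_j=\cE_j$: choose the minimizing $x_{e_i}$ for $i=j+1,j+2,\dots$ in turn. Hence $\Gamma_j(h)\le\|Q_j\|\Gamma_{j_0}(h)$ for $h\perp\fK$ supported in $B_j$. Since $(1+C\ell^{-9})(1+\ell^{-7})\le1+(\ell-1)^{-7}$, property (ii) does not fail.

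\medskip\noindent{\bf Step 3: propagation of (i).}
For $h\perp\fK$ we have $\cE_j(h)\ge2\|h\|_2^2-\Gamma_j(h)$. Apply this to the scalar blocks $h_f=(a_{kf}-1/j)I$. With $I_k=\sum_fa_{kf}^2$, we get
\begin{equation}\label{nash}
\sum_{e,f}a_{ke}a_{ef}a_{kf}\le C(\ell^{-7}I_k+\eps+1/j)\le C\ell^{-7}\iota_\ell .
\end{equation}
Closing $e$ adds $W_{ke}\Xi W_{ef}$ to $W_{kf}$. This increment has mean zero and squared norm at most $Ca_{ke}a_{ef}$. Expanding fourth powers, we find that $I_k$ increases by at most $\zeta+Cr_e$, where
\[
r_e=\sum_fa_{ke}a_{ef}a_{kf}+a_{ke}^2I_e,
\]
$\E_{d_e}\zeta=0$, and
\[
|\zeta|\le C\sum_fa_{kf}^{3/2}(a_{ke}a_{ef})^{1/2}\le C(I_kr_e)^{1/2}.
\]
By \eqref{nash}, $\sum_er_e\le C\ell^{-7}\iota_\ell$. Over the stage, the variables $\zeta+Cr_e$ therefore have total conditional mean at most $C\ell^{-7}\iota_\ell$. Their squares and their total conditional variance are at most $C\ell^{-7}\iota_\ell^2$. By \eqref{freedman}, $I_k$ increases by at most $C\ell^{-5/2}\iota_\ell$, except with probability $2^{-5\ell}$. Columns are treated in the same way. By \eqref{iota} and a union bound, (i) does not fail.

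\medskip\noindent{\bf Step 4: the entries.}
During stage $\ell$, each $W_{kf}$ is a martingale, stopped when $k$ or $f$ is closed. By (i), $\sum_ea_{ke}a_{ef}\le C\iota_\ell$, which bounds its squared jumps and its total conditional variance up to a constant. So all entries move by at most $C\ell\iota_\ell^{1/2}$, except with probability $C2^{-2\ell}$.

We sum over the stages. With probability at least $1-C/m$, all levels $j\ge m$ satisfy
\[
\|W_{kf}\|_2\le C\ell_*^{-18}+Cj^{-0.45}\log j,\qquad \Gamma_j(h)\le\tfrac32(1+\eps j)\|h\|_2^2\quad(h\perp\fK).
\]
For $m_0\le j\le M$ and $N$ large, these bounds make level $j$ good.
\end{proof}

\subsection{Estimates on tensors}
A \emph{type} is one of the symbols $S,S^T$, of charge $+$, or $S^*,\bar S$, of charge $-$. If $\beta=1$, we identify the two types of each charge. At level $j$, a type $W$ stands for the corresponding matrix built from $S_j$. It is closed with $d_e$ or $\bar d_e$ according to its charge.

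Assign types $W_1,\dots,W_r$ to the factors (\emph{legs}) of $\cH_{B_j}^{\otimes r}$. Let an $\cF_j$-measurable tensor evolve by
\[
T_{j-1}=(X_{W_1}^*\otimes\dots\otimes X_{W_r}^*)T_j .
\]
To \emph{flip} a leg of type $W$ is to apply $W$ to it and to change its type to $W^*$. By \eqref{id2}, flips commute with the evolution. Two legs of types $W$ and $\bar W$ may be \emph{contracted}, that is, paired with $\Omega=\sum_i\mathbf e_i\otimes\mathbf e_i$, where $(\mathbf e_i)$ is the canonical basis.

A \emph{pattern} $\omega$ consists of a set of legs to flip, a set of disjoint pairs to contract afterwards, and a partition of the remaining legs. We call a class with at least two legs a \emph{cluster}; the other remaining legs are \emph{single}. Let $T_j^\omega$ be the flipped and contracted tensor, projected on the subspace where the legs of each cluster lie on a common edge. Let $c(\omega)$ be the sum over the clusters of their size minus one, and set
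\[
\Lambda_j=\sum_\omega j^{0.6\,c(\omega)}\|T_j^\omega\|^2 .
\]

\begin{proposition}\label{tensor}
If level $j\ge m_0$ is good, then
\[
\E[\Lambda_{j-1}|\cF_j]\le(1+Cj^{-1.05})\Lambda_j,
\]
where $C$ depends only on $b$ and $r$.
\end{proposition}
\begin{proof}
Put $\alpha=j^{-0.85}$ and $\lambda=j^{0.6}$. Fix $\omega$, and set $z=T_j^\omega$ and $\Lambda^\omega=\lambda^{-c(\omega)}\Lambda_j\ge\|z\|^2$. The weights decrease with time, so it is enough to prove
\begin{equation}\label{goal}
\sum_e\E_{d_e}\big(\|T_{j-1}^\omega\|^2-\|z\|^2\big)\le Cj^{-0.05}\Lambda^\omega .
\end{equation}

\noindent{\bf Step 1: expansion.}
On a leg in a cluster, $X_W^*$ is the restriction to $B_j\setminus\{e\}$ plus a term that carries the component at $e$ to each $f$ through $W_{ef}^*\Xi^*$. A contracted pair is now paired with $(X_WX_W^*\otimes1)\Omega$. By \eqref{id3}, this gives the old contraction plus two terms. Each of them flips one of the two legs, takes the component where both lie on $e$, and applies a bounded functional that is linear in $\Xi$ or in $\bar\Xi$. In all these additional terms we say that the legs concerned are \emph{moved}. Expanding,
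\[
T_{j-1}^\omega=\Big(\bigotimes_{i\text{ single}}X_{W_i}^*\Big)(\Pi_ez+R_e).
\]
Here $\Pi_e$ removes the components in which some cluster lies on $e$, and $R_e$ is the sum of the terms with at least one moved leg.

Consider a term with $s$ moved legs. Let $s'$ be the number of moved legs that belong to clusters, minus the number of clusters moved entirely. A cluster with $k$ moved legs contributes a factor $C\alpha^k$ to the squared norm. If it is moved entirely, the factor is $C\alpha^{k-1}$, because we then sum over $f$ and use $\sum_f\|W_{ef}\|_2^2=b$.

Summing over $e$ produces the pattern $\omega'$ in which the moved legs form one new class. It has $c(\omega')=c(\omega)-s'+s-1$. Therefore
\begin{equation}\label{term}
\sum_e\sup_{d_e}\|\text{term}\|^2\le C\alpha^{s'}\|T_j^{\omega'}\|^2\le C(\alpha\lambda)^{s'}\lambda^{1-s}\Lambda^\omega .
\end{equation}
If $s=1$ then $s'=1$. Hence $\sum_e\sup_{d_e}\|R_e\|^2\le Cj^{-0.25}\Lambda^\omega$.

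\medskip\noindent{\bf Step 2: the single legs.}
Let $1+O_e=\bigotimes_{i\text{ single}}X_{W_i}X_{W_i}^*$ and expand it by \eqref{id3}. Each nontrivial factor acts only on the component of its leg at $e$, up to a flip on the left or on the right. So $\|O_e\|\le C$ and $\sum_e\sup_{d_e}\|O_ez\|^2\le C\|z\|^2$.

In $\langle\Pi_ez,O_e\Pi_ez\rangle$, the terms with one nontrivial factor have mean zero. The others, summed over $e$, are bounded by the squared norms of patterns with one more cluster of size two. They are thus at most $C\lambda^{-1}\Lambda^\omega$. By Cauchy--Schwarz, the left side of \eqref{goal} is at most
\begin{equation}\label{rest}
-\sum_e\|(1-\Pi_e)z\|^2+2\Re\sum_e\langle z,\E_{d_e}R_e\rangle+Cj^{-1/8}\Lambda^\omega .
\end{equation}
Let $\nu$ be the number of clusters. By Bonferroni's inequality, the first term is at most $-\nu\|z\|^2+C\lambda^{-1}\Lambda^\omega$. The error comes from patterns in which two clusters are merged.

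\medskip\noindent{\bf Step 3: the mean of $R_e$.}
If $s\ge3$, or if $s=s'=2$, then \eqref{term} is at most $Cj^{-1.1}\Lambda^\omega$. By Cauchy--Schwarz over the $j$ edges, such a term contributes at most $Cj^{-0.05}\Lambda^\omega$ to \eqref{rest}. A term that moves just one leg, or just one contracted pair, has mean zero.

There remain the terms that move exactly one cluster of size two, of types $W_1,W_2$ say. If the charges agree, the mean is again zero. Otherwise $\E_{d_e}\Xi_1^*\otimes\Xi_2^*=1+O(\alpha)$. By \eqref{term}, the error $O(\alpha)$ contributes at most $Cj^{1/2}\alpha^{3/2}\Lambda^\omega$. Restoring the components in which some cluster lies on $e$ costs at most $C\alpha^{1/2}\|z\|^2$.

We identify the two legs of the cluster with a matrix $x\in\fB$, the other legs being fixed. The main term is then the sum, over the values of the other legs, of
\[
2\Re\langle x,P_\fB(W_1^*x\bar W_2)\rangle=2\|x\|_2^2-2\cE_{W_1,\bar W_2}(x).
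\]
We may take $W_1$ of charge $+$, so that $\cE_{W_1,\bar W_2}$ is a direct summand of $\cE_j$. Since the level is good, the right side is at most $\|x\|_2^2$ if $W_2\ne\bar W_1$ as types. If $W_2=\bar W_1$, it is at most $\|x\|_2^2+|\Tr x|^2/bj$. In that case $\Tr x$ is an allowed contraction, and it lowers $c(\omega)$ by one.

So each cluster of size two has a main term at most $\|z\|^2+(\lambda/j)\Lambda^\omega$. The term $-\nu\|z\|^2$ cancels the first summands, and \eqref{goal} follows.
\end{proof}

\subsection{From tensors to circular ensembles}
We use three more integers $m,R,M$, and let $N$, $M$, $R$, $m$ tend to infinity in this order. Set $B=B_m$ and $C_0=B_{M+R}\setminus B_M$. Let $\mathcal G$ be the event that all levels in $[m,M+R]$ are good. By Proposition \ref{flat}, $\PP(\mathcal G)\ge1-C/m$ for large $N$. Let $\Psi$ be as in Lemma \ref{corner}, and let $\Phi=\Psi_{C_0}$.

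\medskip\noindent{\bf Step 1: the rows of $\Phi$ are asymptotically Gaussian.}
Let $X^{(j)}$ be the map $X_{S_j}$ of the step at level $j$. With $W=S_{M+R}$, and $\Xi$ associated with closing $C_0$,
\[
\Phi=\Phi_0X^{(M)}\cdots X^{(m+1)},\qquad\Phi_0=t_{C_0}^{-1}\Xi W_{C_0B_M}.
\]
By \eqref{id2}, $\Phi_0S_M^*=t_{C_0}\Xi^*(W^*)_{C_0B_M}$. Suppose that level $M+R$ is good. Then the entries of $\Phi_0$ and of $\Phi_0S_M^*$ are $O_R(M^{-0.425})$. By \eqref{id3}, so are those of $\Phi_0\Phi_0^*-1$.

If $\beta=1$, the formula for $\Phi_0S_M^*$ reads $\Phi_0S_M^*=\bar\Phi_0$. Likewise $\Phi S_m^*=\bar\Phi$. As $S_m$ is symmetric and unitary, $\cH_B$ has an orthonormal basis of vectors $\zeta$ with $S_m\zeta=\bar\zeta$. We use this basis, in which $\Phi$ is a real matrix.

Take $r$ legs. They are all of type $S$ if $\beta=1$, and of type $S$ or $\bar S$ if $\beta=2$. Call a pair of legs \emph{admissible} if $\beta=1$ or if its types differ. These are exactly the pairs that can be contracted after flips. For $i_1,\dots,i_r\le b$ and $p'_e=L_e/\sum_{f\in C_0}L_f$, define in $\cH_{C_0}^{\otimes r}$
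\[
T=\sum_{e\in C_0}p'_e\,\mathbf e_{e,i_1}\otimes\dots\otimes\mathbf e_{e,i_r}
-\sum_\pi\bigotimes_{\{k,l\}\in\pi}\frac{\delta_{i_ki_l}}{bR}\,\Omega ,
\]
where $\pi$ runs over the perfect matchings made of admissible pairs.

Contract $T$ along a set $\pi'$ of disjoint admissible pairs. The result has norm $O(R^{-1/2})$. Indeed, in the term $\pi$, each loop of $\pi\cup\pi'$ gives a factor $bR$, and each open path gives a factor $(bR)^{1/2}$ to the norm. If $\pi'$ is not perfect, both sums are therefore $O(R^{-1/2})$, the first by orthogonality. If $\pi'$ is perfect, the term $\pi=\pi'$ cancels the first sum, and the others are $O(1/R)$.

Define $T_M$ by applying $\Phi_0^*$ or $\bar\Phi_0^*$ to each leg of $T$, according to its type. If $c(\omega)=0$, then $\|T_M^\omega\|^2\le C/R+o(1)$ as $M\to\infty$, because $\Phi_0\Phi_0^*\to1$. If $c(\omega)\ge1$, the bounds on the entries give $\|T_M^\omega\|^2=O_R(M^{-0.85c(\omega)})$. Hence $\Lambda_M\le C/R+o(1)$, and Proposition \ref{tensor} yields
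\[
\E[\mathbf 1_{\mathcal G}\|T_m\|^2]\le C/R+o(1).
\]
The same argument with $T=\Omega/bR$ bounds the second moment of $\Sigma=\Phi^*\Phi/bR$ on $\mathcal G$.

Let $\mathcal N_\Sigma$ be the law of a $b\times bm$ matrix with independent centred Gaussian rows of covariance $\Sigma$. The rows are real if $\beta=1$ and circular complex if $\beta=2$. By Wick's formula, the entries of $\bar T_m$ are the differences between the moments of $\sum_ep'_e\delta_{\Phi_e}$ and those of $\mathcal N_\Sigma$. Gaussian laws are determined by their moments, and $\Sigma$ is tight on $\mathcal G$. So for fixed $m$, the L\'evy--Prokhorov distance between these two random measures tends to $0$ in probability on $\mathcal G$.

\medskip\noindent{\bf Step 2: invariance.}
Draw the $n$ edges of $A$ independently from $p'$. Up to the probability $O(1/R)$ of a repetition, they are distinct. By the law of large numbers for $\sum_{f\in C_0}L_f$, the law of $A$ approaches that of Lemma \ref{key} in total variation, and $A$ is independent of $t$.

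The law of $(A,B)$ has density at most $C^n$ with respect to the uniform choice of disjoint sets of these sizes. By Proposition \ref{flat} at level $m+n$, the matrix $Y$ of Lemma \ref{corner} tends to $0$ in probability. Thus
\[
F_{AA}-1-\Phi_AK\Phi_A^*\longrightarrow0\quad\text{in probability.}
\]
The matrix $K$ does not depend on $A$. It is tight for fixed $m$, since the eigenangles of $U_B$ have uniform intensity.

Condition on everything but $A$. By Step 1, on $\mathcal G$ the law of $\Phi_A$ approaches that of a matrix with $bn$ independent, identically distributed Gaussian rows. That law is invariant under left multiplication by $O(bn)$ if $\beta=1$, and by $U(bn)$ if $\beta=2$. Letting finally $m\to\infty$, we see that every limit law of $F_{AA}$ is invariant under conjugation by this group. The same then holds for every limit law $\mu$ of $U_A$.

By construction, $\mu$ is also invariant under $u\mapsto e^{isP}ue^{isP}$, where $P$ is the projection on the first block. Since $n\ge2$, the conjugates of $P$ span the real symmetric matrices if $\beta=1$, and the Hermitian matrices if $\beta=2$.

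For $\beta=1$, the closed group of those $w$ for which $u\mapsto wuw^T$ preserves $\mu$ is therefore $U(bn)$. This group acts transitively on the symmetric unitaries. For $\beta=2$, conjugation invariance shows that $\mu$ is invariant under left multiplication by $e^{2isP}$ and by all its conjugates, hence by $U(bn)$. In both cases $\mu$ is the circular ensemble. This proves Lemma \ref{key} and Theorem \ref{general}.\qed

\section{Proof of Theorem \ref{graphs}}\label{proofgraphs}
Here $b=2$, $V=J\sigma$ and $\tilde V=J\sigma^T$. Conjugation by a symmetric, block diagonal square root of $J$ turns $\tilde V$ into the transpose of $V$. It commutes with $L$ and $t$ and preserves the norms in (H). We may thus check (H) with $\tilde V$ in place of $V^T$.

Below, $W$ is $V$ or, when $\beta=2$, either of $V$ and $\tilde V$. Let $\fB_0$ be the traceless part of $\fB$ if $W=V$, and all of $\fB$ otherwise.

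\subsection{Small amplitudes}
\begin{lemma}\label{criterion}
Let $b$ be arbitrary, $\delta\le1/2$ and $\gamma'\ge1/N$. Suppose that $\cE_{V,W}(x)\ge(1-\delta)\|x\|_2^2-\theta\|x\|_1^2$ on $\fB$, and that $\cE_{V,W}(x)\ge\gamma'\|x\|_2^2$ on $\fB_0$. Then, for $h\in\fB_0$,
\[
\Gamma_{V,W}(h)\le(1+2\delta+1/N)\|h\|_2^2+C\theta\gamma'^{-1}(\log N)\|h\|_1^2 .
\]
\end{lemma}
\begin{proof}
The operators $\cT$ and $\cT^*$ contract the trace norm. So $h_s=e^{-s\cE}h$ satisfies $\|h_s\|_1^2\le b\|h\|_1^2$. Let $\phi(s)=\|h_s\|_2^2$. Then $\Gamma(h)=2\int_0^\infty\phi$, and
\[
2(1-\delta)\phi\le-\phi'+2b\theta\|h\|_1^2,\qquad\phi(s)\le e^{-2\gamma's}\phi(0).
\]
Integrate the first inequality up to $s=\log N/\gamma'$, and the second from there on.
\end{proof}

Assume (a). The inequality
\begin{equation}\label{crude}
|\langle x,\cT x\rangle|\le\sum_{e,f}\|V_{ef}\|\,\|W_{ef}\|\,\|x_e\|_2\|x_f\|_2
\end{equation}
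gives the first assumption of Lemma \ref{criterion}, with $\delta=0$ and $\theta=C\max|\sigma_{ij}|^2$.

For $e\ne f$, the blocks $V_{ef}$ and $W_{ef}$ are supported on one common entry. The blocks $V_{ee}$ and $W_{ee}$ are antidiagonal. Hence $\cE_{V,W}$ splits over the diagonal and antidiagonal parts of $x$. On the first it is the form that defines $\gamma$, and on the second it is at least $1-\theta$. So we may take $\gamma'=\min(\gamma,1/2)$, which exceeds $1/N$ because $\max|\sigma_{ij}|^2\ge1/2N$. Thus (H) holds for large $N$, and case (a) follows from Theorem \ref{general}.

To justify Remark \ref{example}, consider a regular equi-transmitting graph with $\beta=1$. Let $y_v$ be the mean of the numbers $y_j,y_{\bar j}$ over the half-edges $j$ at $v$. The transitions at $v$ form a complete bipartite graph minus a perfect matching, whose normalized gap is at least $1/2$. So the form defining $\gamma$ is at least
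\[
c\sum_v\sum_{j\text{ at }v}\big(|y_j-y_v|^2+|y_{\bar j}-y_v|^2\big)\ge c\sum_{\{u,v\}\in E}|y_u-y_v|^2 .
\]
It follows that $\gamma$ is at least a constant times the gap of the simple random walk on the graph.

\subsection{Fixed degree}
Assume (b), and let $g$ be the girth, so that $c\log N\le g\le C\log N$. The matrix $V$ does not satisfy (H). We show that $S_B$ does, for a suitable sparse set $B$. Paths are non-backtracking sequences of bonds, and distances between edges are taken in the line graph.

\medskip\noindent{\bf Step 1: the set $B$.}
Let $r=\lceil110\log_q\log N\rceil$. Select each edge independently with probability $q^{-2r}$. Let $B$ consist of the selected edges with no other selected edge within distance $r$. Each selected edge is discarded with probability $O(q^{-r})$. By the law of large numbers, $|B|\sim Nq^{-2r}$ in probability. Moreover, drawing $n$ edges from $B$ proportionally to their lengths is asymptotically equivalent, in total variation, to drawing them from $E$.

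Given a bond, choose for each of its $q^{3r}$ descendants at depth $3r$ one descendant at depth $5r$. These belong to $B$ independently, each with probability at least $q^{-2r}/2$. So, with probability $1-o(1)$, every bond has a path of positive length at most $5r$ to $B$. By reversal it also has one from $B$. We fix such a set $B$.

\medskip\noindent{\bf Step 2: the entries of $S_B$.}
Formally, $S_B=\sum_{s\ge1}(V(D^\circ V)^{s-1})_{BB}$ is a sum over paths with endpoints in $B$ and interior outside $B$. A path of length $s$ has an amplitude of modulus $q^{-s/2}$.

Within any $5r$ steps, the classical walk meets $B$ with probability at least $q^{-5r}$. So for some $s_*\le(\log N)^C$, it avoids $B$ during $s_*$ steps with probability at most $e^{-(\log N)^2}$. By Lemma \ref{paths}, $\|(D^\circ V)^{s_*}\|\le N^{-10}$ with probability $1-o(1)$. The series then converges, and the terms $s>s_*$ contribute $O(N^{-9})$.

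Let $r_0=\lfloor g/10\rfloor$. After $s\ge r_0$ steps, the walk is on a given bond with probability at most $q^{-r_0}$. For $s=r_0$ this follows from the girth, and it persists because the chain is doubly stochastic. Apply Lemma \ref{paths} with a large moment, and take a union bound. With probability $1-o(1)$,
\begin{equation}\label{nearfar}
S_B=S_B^{\rm near}+O(N^{-c})\quad\text{entrywise},
\end{equation}
where $S_B^{\rm near}$ is the sum over paths of length at most $r_0$. Each block of $S_B^{\rm near}$ receives at most one path. The same holds for the matrix $W_B$ obtained from $W$ by \eqref{SB}.

Start from a bond of $B$. There is no bond of $B$ at depth $1\le s\le r$. At depth $r<s\le r_0$, distinct bonds of $B$ have distinct ancestors at depth $s-\lfloor r/2\rfloor$. So the rows and columns of $S_B^{\rm near}$ have squared norm at most $Cr_0q^{-r/2}\le C(\log N)^{-54}$. This gives the first condition in (H). By \eqref{crude} and Schur's test, it also gives the first assumption of Lemma \ref{criterion} for $(S_B,W_B)$, with $\delta=C(\log N)^{-54}$ and $\theta=N^{-c}$.

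\medskip\noindent{\bf Step 3: the gap.}
For a path $\pi$, let $\omega_\pi$ be the ratio of its amplitudes under $V$ and under $W$. It has modulus one and is multiplicative under concatenation. Let $\mathcal S$ be the set of paths $\pi:k\to l$ of length at most $10r+1$, with endpoints in $B$ and interior outside $B$. Their amplitudes are at least $(\log N)^{-C}$. Each bond of $B$ starts at least one of them, and is an endpoint of at most $(\log N)^C$.

Consider the entries $(l,k)$ and $(l,\bar k)$ of $S_Bx-xW_B$. By \eqref{nearfar},
\begin{equation}\label{short}
\sum_{\pi\in\mathcal S}\big(|x_{ll}-\omega_\pi x_{kk}|^2+|x_{k\bar k}|^2\big)\le(\log N)^C\big(\cE_{S_B,W_B}(x)+N^{-c}\|x\|_2^2\big).
\end{equation}
For every bond $j$, choose a shortest path $\pi_j:j\to l$ to $B$, trivial if $j$ is in $B$. Set $y_j=\bar\omega_{\pi_j}x_{ll}$. Given a transition $j\to j'$, choose a shortest path $\pi^-:k\to j$ from $B$.

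The concatenation of $\pi^-$, $j\to j'$ and $\pi_{j'}$ lies in $\mathcal S$. So does that of $\pi^-$ and $\pi_j$, unless it is trivial. The two corresponding differences in \eqref{short} have moduli $|y_{j'}-\omega_{j\to j'}\omega_{\pi^-}x_{kk}|$ and $|y_j-\omega_{\pi^-}x_{kk}|$. Their sum bounds $|y_{j'}-\omega_{j\to j'}y_j|$. Each path of $\mathcal S$ is used in this way at most $Cr$ times.

Hence the form that defines $\gamma$, evaluated at $y$, is bounded by the right side of \eqref{short} with a larger $C$. Since $y$ extends the diagonal of $x$, we obtain for $x\in\fB_0$
\[
\gamma\|x\|_2^2\le(\log N)^C\big(\cE_{S_B,W_B}(x)+N^{-c}\|x\|_2^2\big).
\]
Thus Lemma \ref{criterion} applies with $\gamma'\ge N^{-o(1)}$. So $S_B$ satisfies (H), with $|B|$ in place of $N$, with probability $1-o(1)$.

\medskip\noindent{\bf Step 4: conclusion.}
Lemma \ref{key} holds along every sequence that satisfies (H), hence uniformly under (H). Apply it to $S_B$, conditionally on $B$ and on the phases outside $B$. Closing $B\setminus A$ in $S_B$ gives $S_A$. By Step 1, the conclusion of Lemma \ref{key} therefore holds for $V$, after the conjugation made at the start of this section. Proposition \ref{sampling} completes the proof.\qed

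\section{Appendix}
\subsection{Two standard inequalities}
For positive matrices $P,Q$ and an integer $\kappa\ge1$, the Lieb--Thirring inequality \cite{LT} states that
\begin{equation}\label{LT}
\Tr(P^{1/2}QP^{1/2})^\kappa\le\Tr P^\kappa Q^\kappa .
\end{equation}
Let $(M_i)$ be a real martingale starting at $0$, with jumps at most $s$ in modulus and total conditional variance at most $s^2$. Freedman's inequality \cite{Fr} implies that, for an absolute constant $C$ and all $\ell\ge1$,
\begin{equation}\label{freedman}
\PP\big(\sup_i|M_i|\ge C\ell s\big)\le2^{-5\ell}.
\end{equation}

\subsection{Moments of sums over paths}
\begin{lemma}\label{paths}
Assume (b). Let $\mathcal P$ be a set of paths from a bond $k$ to a bond $l$, of length at most $s_*\le(\log N)^C$. Suppose that, for each $s$, the classical walk of length $s$ from $k$ lies in $\mathcal P$ with probability at most $\vartheta$. Let $f=\sum_{\pi\in\mathcal P}c_\pi d^\pi$, where the $c_\pi$ are deterministic, $|c_\pi|=q^{-|\pi|/2}$, and $d^\pi$ is the product of the phases along $\pi$. Then, for fixed $n$ and large $N$,
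\[
\E|f|^{2n}\le(\log N)^{C_n}\vartheta^{n/2}.
\]
\end{lemma}
\begin{proof}
The phases of the two end edges do not affect $|f|$, so we include them. For an $n$-tuple of paths from $k$, let $\mathsf m$ be the number of $n$-tuples of paths from $k$, of lengths at most $s_*$, with the same total multiset of edges. Only such pairs of tuples contribute to $\E|f|^{2n}$, and their amplitudes have the same modulus. By Cauchy--Schwarz,
\[
\E|f|^{2n}\le s_*^n\,\vartheta^{n/2}\max(\E\mathsf m^2)^{1/2},
\]
where the expectation is over $n$ independent walks and the maximum is over their lengths.

The union of the walks has at most $v=n(s_*+2)$ vertices. Cut each walk into pieces of $w=\lfloor g/100\rfloor$ edges, the last possibly shorter, and order the pieces walk by walk. Two pieces are \emph{neighbours} if they lie in the same walk and their ranks differ by at most $10$. A piece is \emph{bad} if it comes within distance $3w$ of an earlier piece that is not its neighbour. In this proof distances are between vertices. Let $\mathsf b$ be the number of bad pieces.

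Take a piece of rank above $11$, and condition on all earlier pieces that are not its neighbours. It starts $10w$ steps later. To be bad, it must start within distance $4w$ of those pieces. This has probability at most $Cvq^{4w}q^{-10w}\le N^{-c}$. Splitting the ranks modulo $11$, we get
\begin{equation}\label{tail}
\PP\big(\mathsf b\ge11(n+i)\big)\le11(vN^{-c})^i\qquad(i\ge0).
\end{equation}

Call a vertex of degree at least $3$ in the union a \emph{branch vertex}. It is visited twice, and by the girth these visits are in pieces that are not neighbours. So it lies on a bad piece. The pieces that are not bad and come within distance $w$ of a given bad piece are within $3w$ of each other. They are thus pairwise neighbours, and there are at most $11$ of them. So at most $12\mathsf b$ pieces come within distance $w$ of a branch vertex. The edges within that distance have total multiplicity at most $12\mathsf bw$.

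Now describe a tuple with the same multiset of edges. Choose its lengths, in at most $v^n$ ways, and cut it into pieces as above. A piece without a branch vertex is forced by what precedes it. A piece with a branch vertex is determined by its last vertex, because $w<g/2$. If it has full length, it uses $w$ of the edges just counted, so there are at most $12\mathsf b+n$ pieces of this kind. Therefore $\mathsf m\le v^{12\mathsf b+2n}$. Since $v\le(\log N)^C$, \eqref{tail} gives $\E\mathsf m^2\le(\log N)^{C_n}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} F. Barra and P. Gaspard. On the level spacing distribution in quantum graphs. {\em J. Stat. Phys.} 101 (2000), 283--319.
\bibitem{BC} S. T. Belinschi and M. Capitaine. Spectral properties of polynomials in independent Wigner and deterministic matrices. {\em J. Funct. Anal.} 273 (2017), 3901--3963.
\bibitem{BKe} G. Berkolaiko and J. P. Keating. Two-point spectral correlations for star graphs. {\em J. Phys. A} 32 (1999), 7827--7841.
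\bibitem{BK} G. Berkolaiko and P. Kuchment. {\em Introduction to Quantum Graphs}. Amer. Math. Soc., 2013.
\bibitem{BSW} G. Berkolaiko, H. Schanz and R. S. Whitney. Leading off-diagonal correction to the form factor of large graphs. {\em Phys. Rev. Lett.} 88 (2002), 104101.
\bibitem{BS} R. Bl\"umel and U. Smilansky. Random-matrix description of chaotic scattering: semiclassical approach. {\em Phys. Rev. Lett.} 64 (1990), 241--244.
\bibitem{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit. Characterization of chaotic quantum spectra and universality of level fluctuation laws. {\em Phys. Rev. Lett.} 52 (1984), 1--4.
\bibitem{BO} A. Borodin and G. Olshanski. Infinite random matrices and ergodic measures. {\em Comm. Math. Phys.} 223 (2001), 87--123.
\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BW} M. Brammall and B. Winn. Quantum ergodicity for quantum graphs without back-scattering. {\em Ann. Henri Poincar\'e} 17 (2016), 1353--1382.
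\bibitem{Fr} D. A. Freedman. On tail probabilities for martingales. {\em Ann. Probab.} 3 (1975), 100--118.
\bibitem{GA} S. Gnutzmann and A. Altland. Universal spectral statistics in quantum graphs. {\em Phys. Rev. Lett.} 93 (2004), 194101.
\bibitem{GHW} A. Guionnet, J. Huang and X. Wang. Bulk universality for polynomials of Wigner matrices. arXiv:2612.10014.
\bibitem{HSW} J. M. Harrison, U. Smilansky and B. Winn. Quantum graphs where back-scattering is prohibited. {\em J. Phys. A} 40 (2007), 14181--14193.
\bibitem{KoS} V. Kostrykin and R. Schrader. The generalized star product and the factorization of scattering matrices on graphs. {\em J. Math. Phys.} 42 (2001), 1563--1598.
\bibitem{KS} T. Kottos and U. Smilansky. Quantum chaos on graphs. {\em Phys. Rev. Lett.} 79 (1997), 4794--4797.
\bibitem{KyS} R. Kyng and S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. {\em Proc. FOCS} (2016), 573--582.
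\bibitem{LT} E. H. Lieb and W. Thirring. Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities. In {\em Studies in Mathematical Physics}, Princeton Univ. Press, 1976, 269--303.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. {\em Combinatorica} 8 (1988), 261--277.
\bibitem{Mehta} M. L. Mehta. {\em Random Matrices}, third edition. Elsevier, 2004.
\bibitem{MPS} P. A. Mello, P. Pereyra and T. H. Seligman. Information theory and statistical nuclear reactions I. {\em Ann. Physics} 161 (1985), 254--275.
\bibitem{Ne} Yu. A. Neretin. Hua-type integrals over unitary groups and over projective limits of unitary groups. {\em Duke Math. J.} 114 (2002), 239--266.
\bibitem{OAI} OpenAI. GOE bulk universality for fixed-degree random regular graphs. Preprint, 2026, github.com/openai/math.
\bibitem{PW} Z. Pluha\v r and H. A. Weidenm\"uller. Universal quantum graphs. {\em Phys. Rev. Lett.} 112 (2014), 144102.
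\bibitem{Tanner} G. Tanner. Unitary-stochastic matrix ensembles and spectral statistics. {\em J. Phys. A} 34 (2001), 8485--8500.
\bibitem{YY} H.-T. Yau and J. Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}
\end{document}
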